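\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{Problem}{Problem}
\newtheorem{proposition}{Proposition}
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\epsilon}
\newcommand{\De}{\Delta}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\begin{document}

\title[Small planar steady flows are globally attractive]
{On the forced Navier--Stokes equation in the plane: global attractivity of small steady states and sharp relaxation rates}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the Navier--Stokes equation on $\R^2$ with a time independent force. We prove that every steady state $U$ which is small in the scale invariant norm $\sup(|x||U|+|x|^2|\nabla U|)$ attracts all of its finite energy perturbations. No symmetry is assumed, the perturbation may be arbitrarily large, and the smallness threshold is an absolute constant.

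Since Hardy's inequality fails in the plane, the energy of the perturbation need not decrease. We work instead in scaled variables adapted to the solution, and compare it with steady flows placed in a uniform stream. We also determine the relaxation rate: for $0<\sigma<1$ and $U$ small enough, the perturbation decays like $t^{-\sigma/2}$ in $L^2$ exactly when the heat flow of its initial value does.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a viscous incompressible fluid which fills the plane and is stirred by a time independent force,
\begin{equation}\label{NS}
u_t+u\cdot\nabla u-\De u+\nabla p=f,\qquad \dv u=0,\qquad x\in\R^2,\ t>0.
\end{equation}
A steady state is a solution of
\begin{equation}\label{steady}
-\De U+\PP\dv(U\otimes U)=\PP f,\qquad \dv U=0,
\end{equation}
where $\PP$ is the Leray projection. We always assume that $U\in W^{1,\infty}(\R^2)$, and we measure it by
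$$
[U]:=\sup_{x\in\R^2}\big(|x||U(x)|+|x|^2|\nabla U(x)|\big).
$$
This quantity is invariant under the scaling $u\mapsto\lambda u(\lambda x,\lambda^2t)$ of \eqref{NS}. The decay $|x|^{-1}$ occurs in the simplest examples. If $f=h(|x|)x^\perp$ with $h\in C_0^\infty(0,\infty)$, then $U=(-\De)^{-1}f$ is a steady state, and for large $|x|$ it equals $x^\perp/|x|^2$ times a multiple of the torque of $f$.

The deviation $v=u-U$ solves
\begin{equation}\label{v}
v_t-\De v+\PP\dv(v\otimes v+U\otimes v+v\otimes U)=0,\qquad v(0)=v_0.
\end{equation}
As $U$ is bounded, the classical two dimensional theory gives, for each $v_0\in L^2_\sigma(\R^2)$, a unique solution $v\in C([0,\infty);L^2_\sigma)\cap L^2_{loc}([0,\infty);H^1)$. The subscript $\sigma$ indicates divergence free fields.

\subsection{Stability of small steady flows: earlier results and the planar obstruction}
The usual approach starts from the identity
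\begin{equation}\label{energy}
\frac12\frac{d}{dt}\|v\|_{L^2}^2=-\|\nabla v\|_{L^2}^2+\int(v\cdot\nabla v)\cdot U\,dx.
\end{equation}
In three dimensions, Hardy's inequality bounds the last term by $C[U]\|\nabla v\|_{L^2}^2$. For this reason small steady states attract finite energy perturbations of any size, see \cite{BM,BBIS,KPS}.

In two dimensions, the results available for large perturbations rely on recovering such a bound. Outside an obstacle, Hardy's inequality survives with a logarithmic loss. Guillod \cite{Gu} proved stability under all $L^2$ perturbations whenever the last term of \eqref{energy} is dominated by the dissipation. He verified this for small flows of subcritical decay, to which a flux carrier may be added. For general flows decaying like $|x|^{-1}$, the bound is recovered by imposing symmetries, on the perturbation as well as on $U$, see \cite{GY,Y2,Gu}. Without symmetry, Maekawa \cite{M} and Higaki \cite{H1,H2} treated small perturbations of particular flows of this decay, outside a disk or a nearly circular obstacle. The introduction of \cite{H2} surveys these results.

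In the whole plane there is no boundary to anchor $v$, and the bound fails for \emph{every} nonzero $U\in L^2$, however small and well localized. Indeed, choose $e\in\R^2$ and a divergence free test field $\varphi$ with $\int(e\cdot\nabla\varphi)\cdot U>0$. Logarithmic cutoffs of the stream function of $e$ give uniformly bounded fields $e_k\in H^1_\sigma$ with $e_k=e$ for $|x|\le k$ and $\|\nabla e_k\|_{L^2}\to0$. For $v=e_k+s\varphi$, the right side of \eqref{energy} tends to $s\int(e\cdot\nabla\varphi)\cdot U+O(s^2)$, which is positive for small $s>0$.

\subsection{Motivation and main results}
Our starting point is the work of Hadadifard and Stefanov \cite{HS} on the forced surface quasi-geostrophic equation with dissipation $(-\De)^{\alpha/2}$, $1<\alpha<2$, which followed that of Dai \cite{Dai}. They show that a steady state which is small in a scale invariant norm attracts localized perturbations of any size, and they find the sharp rates. Their idea is to use the scaled variables of Gallay and Wayne \cite{GW} in the forced problem. In these variables the steady state remains uniformly small, while localized perturbations see a spectral gap. Their estimate for large data uses the embedding $\dot H^{\alpha/2}\subset L^{4/(2-\alpha)}$, which breaks down at $\alpha=2$. We consider the corresponding questions for \eqref{NS}.

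\begin{Problem}\label{Q1}
Does every sufficiently small steady state of \eqref{NS} attract all solutions that differ from it by a field of finite energy?
\end{Problem}

\begin{Problem}\label{Q2}
If so, at what rate?
\end{Problem}

To our knowledge, Problem \ref{Q1} was open even for $U\in C_0^\infty$. The answer is affirmative in the full scale critical class.

\begin{theorem}[Global relaxation]\label{T1}
There is an absolute constant $\eps_0>0$ with the following property. If $U\in W^{1,\infty}(\R^2)$ is a steady state with $[U]\le\eps_0$, then for every $v_0\in L^2_\sigma(\R^2)$ the solution of \eqref{v} satisfies
$$
\lim_{t\to\infty}\|v(t)\|_{L^2}=0.
$$
\end{theorem}

\noindent{\bf Remarks:}
\begin{itemize}
\item The threshold $\eps_0$ does not depend on $v_0$. This is the main point, since small perturbations are handled by standard Lorentz space estimates, see Lemma \ref{pert}(a).
\item No symmetry is required of $U$ or $v_0$, and $U$ may have infinite energy.
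\item It follows that $U$ is the only steady state in $U+H^1$, and that \eqref{v} has no nonzero time periodic solution.
\item We take $U$ as given. Solving \eqref{steady} for a prescribed $f$ is a separate and delicate question, see \cite{Y1,MT} for constructions and \cite{F} for ill-posedness. The theorem concerns the whole plane, and makes no claim about exterior domains.
\end{itemize}

\begin{theorem}[Sharp relaxation rates]\label{T2}
For each $\sigma\in(0,1)$ there is $\eps(\sigma)\in(0,\eps_0]$ such that, if $[U]\le\eps(\sigma)$ and $v_0\in L^2_\sigma(\R^2)$, then as $t\to\infty$
$$
\|v(t)\|_{L^2}=O(t^{-\sigma/2})\quad\Longleftrightarrow\quad\|e^{t\De}v_0\|_{L^2}=O(t^{-\sigma/2}).
$$
\end{theorem}

\noindent{\bf Remarks:}
\begin{itemize}
\item If $v_0\in L^q\cap L^2$, $1<q<2$, and $[U]\le\eps(\frac2q-1)$, we get $\|v(t)\|_{L^2}=O(t^{-(\frac1q-\frac12)})$, with no restriction on the size of $v_0$.
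\item For $U=0$, statements of this type go back to Wiegner \cite{W} and Skal\'ak \cite{Sk}. We do not treat $\sigma\ge1$.
\end{itemize}

Let us describe the proof. We use scaled variables, as does \cite{HS}, but here the time scale $\tau$ is selected by the solution. It is chosen so that the finite energy part $b$ of the flow has a small gradient in the scaled variables. Near the origin, $b$ then looks like a uniform stream $a$. The dissipation gives no control of $|a|$, which is the obstruction seen above. We therefore compare $u$ with a steady flow $Z_{a,\tau}$, driven by the same force and placed in the stream $a$, and we estimate $Z_{a,\tau}$ uniformly in $a$. During one unit of scaled time, the force then passes only a small amount of energy to $b$. After each unit we either double $\tau$, or halve it and gain a fixed drop in the energy. Consequently the scaled time needed to reach $t=T$ is $O(\log T)$. Over that time, the gap between the norms $\dot H^{-1/2}$ and $L^2$ prevails over the growth caused by $b$.

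Several ingredients come from elsewhere. Gallay and Maekawa \cite{GM} combined a logarithmic energy bound with a negative Sobolev norm in their study of unforced flows near a small Oseen vortex, and Section \ref{sec:5} follows that plan. Splitting a solution into a finite energy part and a small part is due to Calder\'on \cite{C}, see also \cite{GP}. Returning the low frequencies of the remainder to the finite energy part after each step is Bourgain's device \cite{Bo}. The improved integrability of Oseen's fundamental solution is the basis of the theory of Finn and Smith \cite{FS}.

The paper is organized as follows. Section \ref{sec:2} collects product, commutator and perturbation estimates. In Section \ref{sec:3} we construct the flows $Z_{a,\tau}$. In Section \ref{sec:4} we introduce the scaled variables and analyze one step. Section \ref{sec:5} contains the logarithmic bound and the proof of Theorem \ref{T1}. Theorem \ref{T2} is proved in Section \ref{sec:6}.

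\section{Preliminaries}\label{sec:2}

\subsection{Function spaces and notation}
We write $\|\cdot\|$, $\|\cdot\|_p$, $\|\cdot\|_{2,\infty}$ for the norms of $L^2$, $L^p$ and weak $L^2$. Also, $\jb x=(1+|x|^2)^{1/2}$ and $B_R=\{|x|<R\}$. The Littlewood--Paley projections $P_j$, $j\in\mathbf Z$, have symbols supported in $2^{j-1}\le|\xi|\le2^{j+1}$. By $\Pi_\lambda$ we denote the sharp Fourier projection onto $|\xi|\le\lambda$. Our convention is that $\dv(g\otimes h)=g\cdot\nabla h$ if $\dv g=0$, and we put $g\odot h=g\otimes h+h\otimes g$.

Throughout, $\eps>0$ is a small number with $[U]\le\eps$, so that $\|U\|_{2,\infty}\lesssim\eps$. Constants denoted by $C$ or implicit in $\lesssim$ are absolute, unless a subscript says otherwise. Constants denoted by $C_*$ may depend on $U$, $v_0$ and the fixed small parameters, but never on the time horizon $T$.

We use the following standard facts, see \cite{BCD,LR}. The kernel of $e^{t\De}\PP\dv$ is bounded by $C(|x|^2+t)^{-3/2}$. If $b$ solves \eqref{NS} with $f=0$ and $b(0)\in H^1_\sigma$, then
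\begin{equation}\label{unforced}
\|b(t)\|^2+2\int_0^t\|\nabla b\|^2ds=\|b(0)\|^2,\qquad t\mapsto\|\nabla b(t)\|\ \text{ is nonincreasing}.
\end{equation}
Finally, the nonlinear and $U$-dependent terms in \eqref{v} are divergences of tensors in $L^2((0,T)\times\R^2)$. Hence
\begin{equation}\label{persist}
v(t)-e^{t\De}v_0\in C([0,T];L^2\cap\dot H^{-1})\qquad\text{for all }T<\infty.
\end{equation}

\subsection{Product and commutator estimates}
For $0<s<1$ we have $\dot H^s\subset L^{\frac2{1-s},2}$ and $L^{\frac2{2-s},2}\subset\dot H^{s-1}$. H\"older's inequality in Lorentz spaces thus gives
\begin{equation}\label{prod}
\|Sz\|_{\dot H^{s-1}}\le C_s\|S\|_{2,\infty}\|z\|_{\dot H^s}.
\end{equation}
Taking $s=\frac14$ and $s=\frac34$, we obtain
\begin{equation}\label{prod2}
\|P_j(SP_kz)\|\lesssim\|S\|_{2,\infty}\,2^{\frac{j+k}2}2^{-\frac{|j-k|}4}\|P_kz\|.
\end{equation}
The next estimate is of a standard type, and its proof is in the Appendix. It matters that only the gradient of $b$ appears on the right.

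\begin{lem}\label{comm}
For $b\in H^1_\sigma$ and $z\in L^2_\sigma$,
$$
\sum_j4^{-j}\Big(\|[P_j,b\cdot\nabla]z\|^2+\|P_j(z\cdot\nabla b)\|^2\Big)\lesssim\|\nabla b\|^2\|z\|^2.
$$
\end{lem}

\subsection{Averages and truncations}
Fix $0\le\rho\in C_0^\infty(B_1)$ with $\int\rho=1$, and let $m_R(b)=\int\rho(x)b(Rx)\,dx$. The Sobolev--Poincar\'e inequality gives $\|b-m_R(b)\|_{L^p(B_{2R})}\le C_pR^{2/p}\|\nabla b\|$ for $p<\infty$. Summing over dyadic radii, we get
\begin{equation}\label{means}
|m_R(b)-m_{R'}(b)|\lesssim\Big(1+\Big|\log\frac R{R'}\Big|\Big)\|\nabla b\|,\qquad
\big\|\jb x^{-\frac1{20}}(b-m_1(b))\big\|_{80}\lesssim\|\nabla b\|.
\end{equation}

Write $U=\nabla^\perp\Psi$, and fix $\chi\in C_0^\infty(B_2)$ with $\chi=1$ on $B_1$. For $\mu>0$, let $\Psi_\mu$ be the mean of $\Psi$ on $1\le\mu|x|\le2$, and set
$$
U^\mu=\nabla^\perp\big(\chi(\mu x)(\Psi-\Psi_\mu)\big).
$$
Then $U^\mu\in H^1_\sigma$ equals $U$ on $B_{1/\mu}$ and vanishes outside $B_{2/\mu}$. Since $|\Psi-\Psi_\mu|\lesssim\eps(1+|\log(\mu|x|)|)$, we have
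\begin{equation}\label{trunc}
[U^\mu]\lesssim\eps,\qquad\|U^\mu\|_{\dot H^{-1}}\lesssim\frac\eps\mu,\qquad\|U^\mu-U^{\mu'}\|^2\lesssim\eps^2\Big(1+\Big|\log\frac\mu{\mu'}\Big|\Big).
\end{equation}
Also, $\|U^\mu\|\lesssim\|U\|_\infty/\mu$. The tail $Q=U-U^\nu$ satisfies
\begin{equation}\label{tail}
\|Q\|_{2,\infty}\lesssim\eps,\qquad\|Q\|_\infty+\|\nabla Q\|\lesssim\eps\nu,\qquad\|Q\otimes Q\|\lesssim\eps^2\nu.
\end{equation}

\subsection{A perturbation lemma}
\begin{lem}\label{pert}
There are absolute constants $c_0>0$ and $M\ge1$ for which the following holds. Let $S\in H^1+L^\infty$ be independent of time, $b\in L^\infty(0,T;H^1_\sigma)$ and $\Sigma\in L^2((0,T)\times\R^2)$. Let $z\in C([0,T];L^2_\sigma)\cap L^2(0,T;H^1)$ solve
\begin{equation}\label{zeq}
z_t-\De z+\PP\dv(b\odot z+S\odot z+z\otimes z)=\PP\dv\Sigma.
\end{equation}
Put $m=\sup_t\|\Sigma(t)\|_{H^{-1/4}}$, and assume $\|z(0)\|+\|S\|_{2,\infty}+\sup_t\|\nabla b(t)\|+m\le c_0$.
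\begin{enumerate}
\item[(a)] If $b=0$ and $\Sigma=0$, then $\sup_t\|z(t)\|+\|z\|_{L^4(0,T;\dot H^{1/2})}\lesssim\|z(0)\|$, uniformly in $T$.
\item[(b)] If $T=1$, then $\sup_t\|z(t)\|\lesssim\|z(0)\|+m$, and
$$
\|z(1)\|_{\dot H^{-1}}\lesssim\|z(0)\|_{\dot H^{-1}}+\|z(0)\|+m,\qquad
\|(I-\Pi_M)z(1)\|\le\tfrac1{10}\|z(0)\|+Cm.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Apply $P_j$ to \eqref{zeq} and pair with $P_jz$. The term $b\cdot\nabla P_jz$ drops out, and we get
\begin{equation}\label{block}
\|P_jz(t)\|\le e^{-4^{j-1}t}\|P_jz(0)\|+\int_0^te^{-4^{j-1}(t-s)}(g_j+h_j)(s)\,ds,
\end{equation}
where
\begin{align*}
g_j&=\|[P_j,b\cdot\nabla]z\|+\|P_j(z\cdot\nabla b)\|+\|P_j\dv(z\otimes z)\|+\mathbf 1_{j\le0}\|P_j\dv\Sigma\|,\\
h_j&=\|P_j\dv(S\odot z)\|+\mathbf 1_{j>0}\|P_j\dv\Sigma\|.
\end{align*}
We use the Chemin--Lerner norm
$$
N(t)^2=\sum_j\Big(\|P_jz\|^2_{L^\infty(0,t;L^2)}+2^j\|P_jz\|^2_{L^4(0,t;L^2)}\Big),
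$$
which controls $z$ in $L^\infty L^2$ and in $L^4\dot H^{1/2}\subset L^4L^4$. Let
$$
G^2=\sum_j4^{-j}\|g_j\|^2_{L^2(0,t)},\qquad H^2=\sum_j8^{-j}\|h_j\|^2_{L^4(0,t)}.
$$
By Young's inequality in time, the first term in \eqref{block} contributes at most $C\|z(0)\|$ to $N$, and the integral at most $C(G+H)$. All the tensors in \eqref{zeq} lie in $L^2L^2$. So the same computation, with every term treated like $g_j$, shows that $N$ is finite. It is continuous by dominated convergence, and $N(0)\lesssim\|z(0)\|$.

In both cases (a) and (b), Lemma \ref{comm} gives $G\lesssim c_0N+N^2+m$. By \eqref{prod2},
$$
8^{-j/2}\|P_j\dv(S\odot z)\|_{L^4L^2}\lesssim c_0\sum_k2^{-\frac{|j-k|}4}2^{\frac k2}\|P_kz\|_{L^4L^2},
$$
and $\|P_j\dv\Sigma\|\lesssim2^{5j/4}m$ for $j>0$. Hence $H\lesssim c_0N+m$. For small $c_0$, a continuity argument yields
$$
N\lesssim\|z(0)\|+m,\qquad G+H\lesssim c_0\|z(0)\|+m.
$$
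This proves (a) and the first claim of (b).

Let $T=1$. For $j\le0$, \eqref{block} gives
$$
2^{-j}\|P_jz(1)\|\le2^{-j}\|P_jz(0)\|+2^{-j}\|g_j\|_{L^2(0,1)}+8^{-j/2}\|h_j\|_{L^4(0,1)}.
$$
Square summing gives the $\dot H^{-1}$ bound, the frequencies $j>0$ being controlled by $N$. Summing \eqref{block} over $2^{j+1}\ge M$ gives
$$
\|(I-\Pi_M)z(1)\|\lesssim(e^{-M^2/16}+c_0)\|z(0)\|+m.
$$
It remains to take $M$ large and $c_0$ small.
\end{proof}

\section{Construction of the steady states in a uniform stream}\label{sec:3}

Given a velocity $a\in\R^2$ and a time scale $\tau>0$, we look for a solution of
\begin{equation}\label{Zeq}
(\tau^{-1}+a\cdot\nabla-\De)Z+\PP\dv(Z\otimes Z)=\PP f.
\end{equation}
The damping $\tau^{-1}$ removes the part of the wake that is older than $\tau$. The stream and the damping become important at distances of order $1/\mu$, where
$$
\mu=|a|+\tau^{-1/2}.
$$
At smaller distances, $Z$ will be close to $U$.

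\begin{proposition}\label{Z}
If $\eps$ is below an absolute constant, then for all $a$ and $\tau$ equation \eqref{Zeq} has a solution $Z=Z_{a,\tau}\in H^1_\sigma$ with
\begin{equation}\label{Zest}
\|Z-U^\mu\|\lesssim\eps,\qquad\|Z\|_{\dot H^{-1}}\lesssim\eps\sqrt\tau,\qquad
\big\|\jb{\mu x}^{\frac1{20}}Z\big\|_{\frac{20}{11}}\lesssim\eps\mu^{-\frac1{10}}.
\end{equation}
In particular, $\|Z\|_{2,\infty}\lesssim\eps$.
\end{proposition}

\begin{proof}
The statement is invariant under scaling and rotations, so we may assume $\mu=1$ and $a=(|a|,0)$. Put $\kappa=1/\tau$. Then $|a|+\sqrt\kappa=1$, so either $|a|\ge\frac12$ or $\kappa\ge\frac14$.

Let $V=U^1$ and $Z=V+Y$. By \eqref{steady}, equation \eqref{Zeq} becomes
\begin{equation}\label{Yeq}
(\kappa+a\cdot\nabla-\De)Y=\PP\dv\Sigma(Y),\qquad\Sigma(Y)=\Sigma_0-V\odot Y-Y\otimes Y,
\end{equation}
where
$$
\Sigma_0=-\nabla(U-V)-a\otimes V-\kappa\Sigma_V+U\otimes U-V\otimes V.
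$$
Here $\Sigma_V$ is the antisymmetric matrix with entries $\pm\chi(\Psi-\Psi_1)$ for which $\dv\Sigma_V=V$. The singular terms $\nabla U$ and $U\otimes U$ cancel on $B_1$, so
\begin{equation}\label{S0}
|\Sigma_0(x)|\lesssim\frac\eps{|x|\jb x}.
\end{equation}

\emph{The kernel.} The operator $(\kappa+a\cdot\nabla-\De)^{-1}\PP\dv$ is a convolution, whose kernel is bounded by a multiple of
$$
k(x)=\int_0^\infty\frac{e^{-\kappa t}\,dt}{(|x-at|^2+t)^{3/2}}.
$$
We claim that
\begin{equation}\label{k}
k(x)\lesssim\frac1{|x|}\quad(|x|\le2),\qquad k(x)\lesssim\frac1{x_2^2+|x|}\quad(|x|\ge2).
\end{equation}
For $|x|\le2$ we have $|x-at|^2+t\gtrsim|x|^2+t$, which gives the first bound. For $|x|\ge2$ we have $|x|\le|x-at|+t$, and hence $|x-at|^2+t\ge|x|/2$. If $|a|\ge\frac12$, it follows that
$$
k(x)\lesssim\int_{\R}\big((x_1-|a|t)^2+x_2^2+|x|\big)^{-3/2}dt\lesssim(x_2^2+|x|)^{-1}.
$$
If $|a|<\frac12$, then $\kappa>\frac14$, and splitting the integral at $t=|x|$ gives $k(x)\lesssim|x|^{-3}$. This proves \eqref{k}.

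Let $\varpi=\jb x^{1/20}$. By \eqref{k}, the integral of $(\varpi k)^{5/3}$ over $R\le|x|\le2R$, $R\ge2$, is at most $CR^{\frac1{12}+\frac32-\frac53}=CR^{-\frac1{12}}$. Thus
\begin{equation}\label{k2}
k(x)\lesssim|x|^{-1}\ \text{ on }\R^2,\qquad\|\varpi k\|_{5/3}\lesssim1.
\end{equation}

\emph{The fixed point.} We use the norm $\|Y\|_{\mathcal Y}=\|\varpi Y\|_{20/11}+\|Y\|_4$, which also controls $\|Y\|$ and $\|Y\|_{5/2}$. Since $\varpi(x)\lesssim\varpi(x-y)\varpi(y)$, the inequalities of Young and Hardy--Littlewood--Sobolev, together with \eqref{k2}, give
$$
\big\|k*|\Sigma|\big\|_{\mathcal Y}\lesssim\|\varpi\Sigma\|_{20/19}+\|\Sigma\|_{L^{4/3,4}}.
$$
For $\Sigma=\Sigma_0$, the right side is $O(\eps)$ by \eqref{S0}. For a product, we have
$$
\|\varpi\,g\otimes h\|_{20/19}+\|g\otimes h\|_{L^{4/3,4}}\lesssim\big(\|\varpi g\|_{20/11}+\|g\|_{2,\infty}\big)\|h\|_{\mathcal Y}.
$$
The bracket is $O(\eps)$ for $g=V$, and $O(\|g\|_{\mathcal Y})$ in general. So \eqref{Yeq} can be solved by contraction, with
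$$
\|Y\|_{\mathcal Y}+\|\varpi\Sigma(Y)\|_{20/19}\lesssim\eps.
$$
This gives the first and third bounds in \eqref{Zest}. As $U$ is bounded, $\Sigma(Y)\in L^2$, and therefore $Y\in H^1_\sigma$.

\emph{Low frequencies.} By the Hausdorff--Young inequality, $\|\widehat{\Sigma(Y)}\|_{20}\lesssim\eps$. By \eqref{Yeq} and H\"older's inequality,
$$
\|Y\|_{\dot H^{-1}}\lesssim\eps\,\big\|(\kappa+|a||\xi_1|+|\xi|^2)^{-1}\big\|_{20/9}.
$$
The last norm is $O(1)$ if $\kappa\ge\frac14$. If $|a|\ge\frac12$, the substitution $\xi=(\kappa\zeta_1,\sqrt\kappa\zeta_2)$ shows that it is $O(\kappa^{-13/40})$. In both cases it is $O(\kappa^{-1/2})$. Together with \eqref{trunc}, this gives the second bound.
\end{proof}

\section{The scaled variables and one step of the evolution}\label{sec:4}

\subsection{Scaled variables}
Given a starting time $t_0$ and a scale $\tau$, we pass to the variables
\begin{equation}\label{scaled}
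\tilde u(x,t)=\sqrt\tau\,u(\sqrt\tau x,t_0+\tau t),\qquad\tilde U(x)=\sqrt\tau\,U(\sqrt\tau x).
\end{equation}
This preserves the equation and $[U]$, as well as the $L^2$ and weak $L^2$ norms. A stream velocity $a$ and a cutoff parameter $\nu$ become $\sqrt\tau a$ and $\sqrt\tau\nu$.

Fix $\nu>0$ and let $Q=U-U^\nu$. This piece carries the infinite energy of $U$. Let $\eta>0$ be small and $A$ be large. We call
$$
u(t_0)=b^\ini+z^\ini+Z_{a,\tau}+Q,\qquad b^\ini\in H^1_\sigma,\quad z^\ini\in L^2_\sigma,
$$
an \emph{admissible decomposition at scale $\tau$} if
\begin{equation}\label{adm}
a=m_{\sqrt\tau}(b^\ini),\qquad\sqrt\tau\|\nabla b^\ini\|\le\eta,\qquad\|z^\ini\|+\tau^{-1/2}\|z^\ini\|_{\dot H^{-1}}\le A\eps.
\end{equation}
This notion is invariant under \eqref{scaled}. It places no restriction on $\|b^\ini\|$ or on $a$. The constants will be chosen in the order $A$, $\eta$, $\eps$.

\subsection{The drift of the stream}
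We first show that the stream seen at the origin changes slowly.

\begin{lem}\label{drift}
Let $b$ solve \eqref{NS} with $f=0$, where $b(0)\in H^1_\sigma$ and $\|\nabla b(0)\|\le\eta\le1$. Let $a=m_1(b(0))$ and $\mu=1+|a|$. Then, for $0\le t\le1$,
$$
|m_1(b(t))-a|+\big\|\jb x^{-\frac1{20}}(b(t)-a)\big\|_{80}\lesssim\eta\log(2\mu).
$$
\end{lem}

\begin{proof}
By \eqref{unforced}, $\|\nabla b(t)\|\le\eta$. Let $\rho_\mu=\mu^{-2}\rho(x/\mu)$ and $\alpha(t)=m_\mu(b(t))$. Then
$$
\alpha'=-\int\nabla\rho_\mu\cdot\nabla b-\int\rho_\mu\,b\cdot\nabla b-\int\rho_\mu\nabla p.
$$
The first term is $O(\eta\mu^{-2})$. Since $\|b\|_{L^2(B_\mu)}\lesssim\mu(|\alpha|+\eta)$, the second is $O(\eta(|\alpha|+\eta)/\mu)$. The function $-\De p=\sum\partial_ib_k\,\partial_kb_i$ has $L^1$ norm at most $\eta^2$, so the third term is bounded by $C\eta^2\|\rho_\mu*|x|^{-1}\|_\infty\lesssim\eta^2/\mu$. Thus
$$
|\alpha'|\lesssim\eta(1+|\alpha|)/\mu.
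$$
By \eqref{means}, $|\alpha(0)|\lesssim\mu$. Gronwall's inequality gives $|\alpha(t)|\lesssim\mu$, and then $|\alpha(t)-\alpha(0)|\lesssim\eta$. Both claims now follow from \eqref{means}.
\end{proof}

\subsection{One step}
\begin{proposition}\label{step}
Let $A$ be a sufficiently large absolute constant. There is an absolute constant $K$ such that the following holds if $\eta$ is small enough and $\eps$ is small enough in terms of $\eta$. Suppose that $u(t_0)$ has an admissible decomposition at scale $\tau$, and that
\begin{equation}\label{side}
\nu^2\tau\,(1+\|b^\ini\|^2)\le1.
\end{equation}
\begin{enumerate}
\item[(i)] On $[t_0,t_0+\tau]$ we can write $u=b+S$, with $b(t)\in H^1_\sigma$, $\tau\|\nabla b(t)\|^2\le\eta^2$ and $\|S(t)\|_{2,\infty}\lesssim\eps$.
\item[(ii)] The field $u(t_0+\tau)$ has an admissible decomposition $b^\out+z^\out+Z_{a',\tau'}+Q$ at a scale $\tau'$, where one of the following holds:
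\begin{align*}
&\tau'=2\tau\quad\text{and}\quad\|b^\out\|^2\le\|b^\ini\|^2+K\eps^2,\\
&\tau'=\tau/2\quad\text{and}\quad\|b^\out\|^2\le\|b^\ini\|^2+K\eps^2-\eta^2/4.
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{scaled} we may assume $t_0=0$ and $\tau=1$. Let $Z=Z_{a,1}$ and $\mu=1+|a|$. Let $b$ be the solution of the \emph{unforced} equation with $b(0)=b^\ini$, and define $z$ by
$$
u=b+z+Z+Q.
$$
Then $z=v+U^\nu-b-Z$ belongs to $C([0,1];L^2_\sigma)\cap L^2(0,1;H^1)$, and $z(0)=z^\ini$.

\emph{Step 1: the remainder.} Choose $\Sigma_Z$ with $\dv\Sigma_Z=Z$ and $\|\Sigma_Z\|=\|Z\|_{\dot H^{-1}}$. Subtract \eqref{Zeq} and the equation for $b$ from \eqref{NS}, and note that $a\cdot\nabla Z=\dv(a\odot Z)$. We find that $z$ solves \eqref{zeq}, with $Z+Q$ in place of $S$ and
$$
\Sigma=\Sigma_Z-(b-a)\odot Z+\nabla Q-Q\odot(b+Z)-Q\otimes Q.
$$
The main term is $(b-a)\odot Z$. By Lemma \ref{drift}, \eqref{Zest} and $\jb x\le\jb{\mu x}$,
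\begin{equation}\label{key}
\|(b-a)\odot Z\|_{\frac{16}9}\lesssim\big\|\jb x^{-\frac1{20}}(b-a)\big\|_{80}\big\|\jb x^{\frac1{20}}Z\big\|_{\frac{20}{11}}
\lesssim\eta\log(2\mu)\,\eps\mu^{-\frac1{10}}\lesssim\eps.
\end{equation}
By \eqref{Zest}, \eqref{tail}, \eqref{unforced} and \eqref{side}, the term $Q\odot Z$ is $O(\eps)$ in $L^{20/11}$, and the remaining terms are $O(\eps)$ in $L^2$. The spaces $L^{16/9}$, $L^{20/11}$ and $L^2$ all embed in $H^{-1/4}$. Hence
$$
\sup_{0\le t\le1}\|\Sigma(t)\|_{H^{-1/4}}\lesssim\eps,
$$
with a constant independent of $A$. If $\eta$ and $A\eps$ are small, Lemma \ref{pert}(b) applies and gives
\begin{equation}\label{zbound}
\sup_{0\le t\le1}\|z(t)\|+\|z(1)\|_{\dot H^{-1}}\lesssim A\eps,\qquad\|(I-\Pi_M)z(1)\|\le\tfrac1{10}A\eps+C\eps.
\end{equation}
Once $A$ is fixed, this proves (i) with $S=z+Z+Q$.

\emph{Step 2: the new scale.} Let $g=\|\nabla b(1)\|\le\eta$, and set
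$$
b^\out=b(1)+\Pi_Mz(1),\qquad\tau'=\begin{cases}2,&g\le\eta/2,\\ 1/2,&g>\eta/2.\end{cases}
$$
By \eqref{zbound}, $\|\nabla b^\out\|\le g+CMA\eps$. So $\sqrt{\tau'}\|\nabla b^\out\|\le\eta$ in both cases, provided $\eps$ is small in terms of $\eta$. By \eqref{unforced}, $\|b(1)\|^2\le\|b^\ini\|^2-2g^2$. Therefore
$$
\|b^\out\|^2\le\|b(1)\|^2+2g\|z(1)\|_{\dot H^{-1}}+\|z(1)\|^2\le\|b^\ini\|^2-g^2+CA^2\eps^2.
$$
This gives the energy inequalities in (ii), with $K=CA^2$.

\emph{Step 3: the new stream.} Let $a'=m_{\sqrt{\tau'}}(b^\out)$ and $\mu'=|a'|+\tau'^{-1/2}$. By Lemma \ref{drift}, \eqref{means} and \eqref{zbound},
$$
|a'-a|\lesssim\eta\log(2\mu)+A\eps.
$$
For small $\eta$ and $\eps$ we get $|a'-a|\le\mu/4$, and so $\mu/4\le\mu'\le4\mu$. Now \eqref{Zest} and \eqref{trunc} give
$$
\|Z-Z_{a',\tau'}\|+\|Z-Z_{a',\tau'}\|_{\dot H^{-1}}\lesssim\eps.
$$
The new remainder is $z^\out=(I-\Pi_M)z(1)+Z-Z_{a',\tau'}$. Since $M\ge1$, \eqref{zbound} shows that
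$$
\|z^\out\|+\tau'^{-1/2}\|z^\out\|_{\dot H^{-1}}\le\frac{1+\sqrt2}{10}A\eps+C\eps,
$$
with $C$ independent of $A$. This is at most $A\eps$ if $A\ge2C$, so the new decomposition is admissible.
\end{proof}

\section{A priori estimates for large solutions}\label{sec:5}

\subsection{A logarithmic bound for the dissipation}
\begin{proposition}\label{log}
Let $\eta$ be small enough, and $\eps$ small enough in terms of $\eta$. Let $v_0\in L^2_\sigma$. Then, for every sufficiently large $T$, the solution can be written on $[0,T]$ as $u=b+S$, with $b(t)\in H^1_\sigma$ and
$$
\sup_{0\le t\le T}\|S(t)\|_{2,\infty}\lesssim\eps,\qquad\int_0^T\|\nabla b(t)\|^2dt\le C_*+2\eta^2\log T.
$$
\end{proposition}

\begin{proof}
Let $T\ge2$ and $\nu=1/T$. For $\tau\le1$, put
$$
b^\ini=\Pi_{\tau^{-1/2}}v_0+U^\nu,\qquad a=m_{\sqrt\tau}(b^\ini),\qquad z^\ini=(I-\Pi_{\tau^{-1/2}})v_0-Z_{a,\tau}.
$$
Then $u(0)=b^\ini+z^\ini+Z_{a,\tau}+Q$. As $\tau\to0$, the quantities
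$$
\sqrt\tau\|\nabla\Pi_{\tau^{-1/2}}v_0\|,\qquad\|(I-\Pi_{\tau^{-1/2}})v_0\|,\qquad\sqrt\tau\|\nabla U^\nu\|,\qquad\sup_{\mu\ge\tau^{-1/2}}\|U^\mu\|
$$
tend to zero, uniformly in $\nu\le1$. By \eqref{Zest}, and since $A$ is large, the decomposition is admissible at some scale $\tau_0\le1$ which does not depend on $T$. By \eqref{trunc}, the energy $E_0=\|b^\ini\|^2$ is at most $C_*+C\eps^2\log T$.

We now apply Proposition \ref{step} repeatedly. This produces scales $\tau_n$, times $t_{n+1}=t_n+\tau_n$ with $t_0=0$, and energies $E_n\ge0$ of the parts $b^\ini$ at the times $t_n$. Suppose that $n$ steps have been made and that $t_n<T$. Let $n_+$ of these steps have doubled the scale and $n_-$ have halved it. We have $\tau_n\le2T$, because $\tau_n\le2\tau_{n-1}\le2t_n$ if $n\ge1$. Hence
$$
n_+-n_-\le\log_2(2T/\tau_0).
$$
Summing the inequalities in Proposition \ref{step}(ii), we get
$$
E_n+\frac{\eta^2}4n_-\le E_0+K\eps^2\big(2n_-+\log_2(2T/\tau_0)\big).
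$$
If $16K\eps^2\le\eta^2$, it follows that
\begin{equation}\label{count}
E_n+\frac{\eta^2}8n_-\le C_*+C\eps^2\log T.
\end{equation}
In particular $\nu^2\tau_n(1+E_n)\le C_*T^{-1}\log T$. So \eqref{side} holds if $T$ is large, independently of $n$, and the next step can be made.

By \eqref{count}, if $\eps/\eta$ is small,
$$
n=2n_-+(n_+-n_-)\le C_*+\Big(\frac{C\eps^2}{\eta^2}+\frac1{\log2}\Big)\log T\le C_*+2\log T.
$$
Thus the time $T$ is reached after at most $C_*+2\log T$ steps. We define $b$ and $S$ on each step by Proposition \ref{step}(i). Each step contributes at most $\eta^2$ to $\int\|\nabla b\|^2dt$.
\end{proof}

\subsection{Differences of solutions in negative Sobolev spaces}
\begin{lem}\label{diff}
Let $\frac12\le s<1$. There are $c_s,C_s>0$ with the following property. Let $v,v'$ solve \eqref{v}, and let $w=v-v'$ satisfy $w(0)\in\dot H^{-s}$. Suppose that $U+v=b+S$ on $[0,T]$, where $b\in L^2(0,T;H^1_\sigma)$ and
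$$
\sup_{0\le t\le T}\big(\|S(t)\|_{2,\infty}+\|U+v'(t)\|_{2,\infty}\big)\le c_s.
$$
Then there is $t\in[T/2,T]$ with
$$
\|w(t)\|^2\le C_sT^{-s}\|w(0)\|^2_{\dot H^{-s}}\exp\Big(C_s\int_0^T\|\nabla b\|^2dt\Big).
$$
\end{lem}

\begin{proof}
By \eqref{persist}, $w\in C([0,T];\dot H^{-s})$. It solves
$$
w_t-\De w+\PP(b\cdot\nabla w)+\PP\dv\big(S\otimes w+w\otimes(U+v')\big)=0.
$$
Let $J=\sum_j4^{-sj}\|P_jw\|^2$, which is comparable to $\|w\|^2_{\dot H^{-s}}$. Apply $P_j$, pair with $4^{-sj}P_jw$, and sum. By Lemma \ref{comm}, and by \eqref{prod} with $1-s$ in place of $s$,
$$
J'+c\|w\|^2_{\dot H^{1-s}}\le C\|\nabla b\|\,\|w\|\,\|w\|_{\dot H^{1-2s}}+C_s'c_s\|w\|^2_{\dot H^{1-s}},
$$
where $c>0$ is absolute and $C_s'$ comes from \eqref{prod}. Interpolation gives $\|w\|\,\|w\|_{\dot H^{1-2s}}\le\|w\|_{\dot H^{-s}}\|w\|_{\dot H^{1-s}}$. So, if $c_s$ is small,
$$
J'+\frac c2\|w\|^2_{\dot H^{1-s}}\le C\|\nabla b\|^2J.
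$$
By Gronwall's inequality, both $\sup_{[0,T]}J$ and $\int_0^T\|w\|^2_{\dot H^{1-s}}dt$ are at most a multiple of
$$
L=J(0)\exp\Big(C\int_0^T\|\nabla b\|^2dt\Big).
$$
Choose $t\in[T/2,T]$ with $\|w(t)\|^2_{\dot H^{1-s}}\lesssim L/T$, and use $\|w\|\le\|w\|_{\dot H^{-s}}^{1-s}\|w\|_{\dot H^{1-s}}^s$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Fix $\eta$ so small that Proposition \ref{log} applies and $2C_{1/2}\eta^2\le\frac14$, where $C_{1/2}$ is the constant of Lemma \ref{diff}. Then fix $\eps=\eps_0$ so small that Proposition \ref{log} applies, its bound for $\|S\|_{2,\infty}$ is at most $c_{1/2}/3$, and $\|U\|_{2,\infty}\le\frac13\min(c_0,c_{1/2})$. These choices do not involve $v_0$.

Let $\delta>0$ be small, and choose $\lambda>0$ with $\|\Pi_\lambda v_0\|\le\delta$. Let $v'$ be the solution of \eqref{v} with data $\Pi_\lambda v_0$. Lemma \ref{pert}(a), with $S=U$, gives $\sup_{t\ge0}\|v'(t)\|\lesssim\delta$. The difference $w=v-v'$ has initial value $(I-\Pi_\lambda)v_0\in\dot H^{-1/2}$. By Proposition \ref{log} and Lemma \ref{diff} with $s=\frac12$, for each large $T$ there is $t\in[T/2,T]$ with
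$$
\|w(t)\|^2\le C_*T^{-\frac12+\frac14}\|w(0)\|^2_{\dot H^{-1/2}}.
$$
Taking $T$ large, we find a time $t$ at which $\|v(t)\|\lesssim\delta$. By Lemma \ref{pert}(a), started at that time, $\|v\|\lesssim\delta$ at all later times. Since $\delta$ is arbitrary, $\|v(t)\|\to0$. \qed

\section{A posteriori estimates: the sharp rates}\label{sec:6}

We prove Theorem \ref{T2}. Let $s=\frac{1+\sigma}2$, and choose $\eps(\sigma)\le\eps_0$ so that $\|U\|_{2,\infty}\le c_s/4$. Constants in this section may depend on $\sigma$, $U$ and $v_0$. By Plancherel's theorem, the following three statements are equivalent:
\begin{equation}\label{equiv}
\|e^{t\De}v_0\|=O(t^{-\frac\sigma2}),\qquad\|\Pi_\lambda v_0\|=O(\lambda^\sigma),\qquad\|P_jv_0\|=O(2^{j\sigma}),
\end{equation}
where $t\to\infty$, $\lambda\to0$ and $j\to-\infty$, respectively. By Theorem \ref{T1}, we can fix $t_1\ge1$ so that $\sup_{t\ge t_1}\|v(t)\|$ is as small as we need.

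\subsection{The upper bound}
Assume \eqref{equiv}. Since $\sigma<1$, \eqref{persist} shows that $\|\Pi_\lambda v(t_1)\|\le C\lambda^\sigma$ for $\lambda\le1$. As $s>\sigma$, a dyadic summation gives
$$
\|(I-\Pi_\lambda)v(t_1)\|_{\dot H^{-s}}\le C\lambda^{\sigma-s}.
$$
Let $T\ge1$ and $\lambda=T^{-1/2}$. Let $v'$ solve \eqref{v} for $t\ge t_1$, with $v'(t_1)=\Pi_\lambda v(t_1)$. By Lemma \ref{pert}(a), $v'$ stays small and $\|v'(t)\|\le C\lambda^\sigma$. Apply Lemma \ref{diff} from the time $t_1$, with $b=0$ and $S=U+v$. It gives $t\in[t_1+T/2,t_1+T]$ with
$$
\|v(t)\|\le C\lambda^\sigma+CT^{-s/2}\lambda^{\sigma-s}\le CT^{-\sigma/2}.
$$
Lemma \ref{pert}(a), started at $t$, yields $\|v(t_1+T)\|\le CT^{-\sigma/2}$.

\subsection{Sharpness}
Conversely, assume $\|v(t)\|=O(t^{-\sigma/2})$. For $r\ge t_1$, H\"older's inequality and Lemma \ref{pert}(a) give
$$
\int_r^{2r}\|v\|_{\dot H^{1/2}}\,dt\le Cr^{\frac34}\|v(r)\|\le Cr^{\frac34-\frac\sigma2}.
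$$
Summing over dyadic $r$, we get $\int_0^T\|v\|_{\dot H^{1/2}}\,dt\le CT^{\frac34-\frac\sigma2}$ for $T\ge1$. Moreover, by \eqref{prod},
$$
\|P_j\dv(v\otimes v+U\odot v)\|\le C2^{3j/2}\|v\|_{\dot H^{1/2}}.
$$
Let $j\le0$ and $T=4^{-j}$. Duhamel's formula for \eqref{v} gives
$$
e^{-4}\|P_jv_0\|\le\|e^{T\De}P_jv_0\|\le C\|v(T)\|+C2^{3j/2}\int_0^T\|v\|_{\dot H^{1/2}}\,dt\le C2^{j\sigma}.
$$
This is \eqref{equiv}, and Theorem \ref{T2} is proved. \qed

\appendix

\section{Proof of Lemma \ref{comm}}
Fix $j$. Write $b=b^<+b^>$ with $b^<=\sum_{k\le j-4}P_kb$, and let $\tilde z_j=\sum_{|k-j|\le2}P_kz$. By Bernstein's inequality,
$$
\|\nabla b^<\|_\infty\lesssim2^j\|\nabla b\|,\qquad\|b^>\|\lesssim2^{-j}\|\nabla b\|.
$$

In the terms containing $b^<$, the frequency supports allow us to replace $z$ by $\tilde z_j$. Writing the commutator as an integral against the kernel of $P_j$ and using the mean value theorem, we get
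$$
\|[P_j,b^<\cdot\nabla]z\|+\|P_j(z\cdot\nabla b^<)\|\lesssim\|\nabla b^<\|_\infty\|\tilde z_j\|\lesssim2^j\|\nabla b\|\,\|\tilde z_j\|.
$$
In the terms containing $b^>$ we do not use the commutator structure. First,
$$
\|b^>\cdot\nabla P_jz\|\le\|b^>\|\,\|\nabla P_jz\|_\infty\lesssim2^j\|\nabla b\|\,\|P_jz\|.
$$
Next, since $b$ and $z$ are divergence free, Bernstein's inequality from $L^1$ to $L^2$ gives
$$
\|P_j(b^>\cdot\nabla z)\|+\|P_j(z\cdot\nabla b^>)\|\lesssim4^j\sum_{k\ge j-3}\|P_kb\|\,\|z\|
\lesssim2^j\|z\|\sum_{k\ge j-3}2^{j-k}\|\nabla P_kb\|.
$$
After division by $2^j$, each of the three right sides is a sequence in $\ell^2(\mathbf Z)$ of norm at most $C\|\nabla b\|\,\|z\|$. \qed

\end{document}
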